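\documentclass[11pt,reqno,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,linkcolor=blue]{hyperref}
\newtheorem{maintheorem}{Theorem}
\newtheorem{lemma}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\def\ep{\epsilon}
\def\om{\omega}
\def\e{\mathbf e}
\def\m{\mathfrak m}
\def\wt{\mathsf t}
\def\W{\mathcal W}
\def\K{\mathcal K}
\def\D{\mathcal D}
\def\F{\mathcal F}
\def\T{\mathcal T}
\def\LL{\mathcal L}
\DeclareMathOperator{\var}{Var}

\begin{document}
\title{Heat conduction through a heavy piston\\ between Sinai billiards}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study finitely many particles which move in dispersing billiards with finite horizon and interact only through a wall with one degree of freedom and mass $M$. We prove that, on the time scale $M$, their adiabatic invariants converge to an explicit reversible diffusion, and that the gases reach a common temperature. This is the second, thermal stage of the adiabatic piston problem. The averaging theorems of \cite{NS,Wr} cover the time scale $M^{1/2}$, on which no heat is exchanged.
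\end{abstract}

\section{Introduction}
Let $Q_1(X),\dots,Q_n(X)$ be billiard tables whose shape depends on a real number $X$. We regard $X$ as the position of a piston of mass $M=\ep^{-2}$ in a potential $U$, and we put a point particle of unit mass in each table. Several tables may coincide, so a chamber can hold any number of particles. The particles collide elastically with the walls and do not collide with each other. Let $v_i$ be their speeds, let $S_i(X)$ be the area of $Q_i(X)$, and put $w=\dot X/\ep$. We fix the energy and introduce the adiabatic invariants $J=(J_1,\dots,J_n)$:
\[
\tfrac12w^2+U(X)+\tfrac12\sum_iv_i^2=1,\qquad J_i=\tfrac12v_i^2S_i(X).
\]
The adiabatic piston problem asks how such a system reaches equilibrium when $M$ is large. Two stages are expected:
\begin{itemize}
\item a \emph{mechanical stage}, of duration $M^{1/2}$, in which $J$ is constant and the piston oscillates in the potential $U_J=U+\sum_iJ_i/S_i$;
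\item a \emph{thermal stage}, of duration $M$, in which heat passes through the piston and the temperatures become equal.
\end{itemize}
The problem appears in Lieb's list \cite{Li}, and the two stages are described at a physical level in \cite{GPL}. The first stage is a theorem \cite{NS,Wr}. As far as we know, the second has not been derived from the equations of motion for any billiard model. In this paper we derive it for Sinai billiards, with any number of particles.

We make three assumptions. The first two are as follows.
\begin{enumerate}
\item[(H1)] $U$ is $C^\infty$, $\min U<1$, and $\{U\le1\}$ is a compact interval. For $X$ near this interval, $Q_i(X)$ is a flat torus with finitely many disjoint convex scatterers removed, and every line meets the interior of a scatterer. The support functions $h(\theta,X)$ of the scatterers are $C^\infty$, and $R=h+\partial_\theta^2h>0$.
\item[(H2)] $U_J''>0$ on $\{U\le 1\}$ for every nonzero $J\in[0,\infty)^n$.
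\end{enumerate}
Write $\e(\theta)=(\cos\theta,\sin\theta)$, $u=\partial_Xh$, $V=\dot X$ and $\eta=1/M$. Between collisions $\dot V=-\eta U'(X)$. When a particle with velocity $\mathbf v$ hits the point with normal $\e(\theta)$,
\begin{equation}\label{rule}
\mathbf v^+=\mathbf v+2\lambda\e(\theta),\qquad V^+=V-2\eta\lambda u,\qquad
\lambda=\frac{uV-\mathbf v\cdot\e(\theta)}{1+\eta u^2}.
\end{equation}
We call $\lambda$ the impulse. In terms of $w$, the energy surface $\Omega$ and its normalized Liouville measure $\mu$ do not depend on $M$. The flow $x\mapsto x_t$ is defined almost everywhere and preserves $\mu$.

For a fixed table $Q=Q_i(X)$, let $F$ be the collision map and $\m_X$ its smooth invariant probability measure. Let $\varphi$ be the angle of reflection and $\tau$ the free path, with mean $\bar\tau_i=\pi S_i/|\partial Q_i|$. A superscript $+$ refers to the next collision. Set
\[
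A=4u^+\cos\varphi^++\tau S_i'/S_i,\qquad
\sigma_i^2(X)=\m_X(A^2)+2\sum_{k\ge1}\m_X(A\cdot A\circ F^k).
\]
The two terms of $A$ have means $\mp\pi S_i'/|\partial Q_i|$, so $\m_X(A)=0$. The last assumption says that each particle feels the piston.
\begin{enumerate}
\item[(H3)] For each $i$, $\sigma_i^2(X)>0$ for a dense set of $X$.
\end{enumerate}
It can be checked on a single periodic orbit (Lemma \ref{livsic}).

Let $\D=\{J\in(0,\infty)^n:\min U_J<1\}$ and $w_J=\sqrt{2(1-U_J)}$. With $v_i=\sqrt{2J_i/S_i}$ and integrals over $\{U_J<1\}$, define
\begin{equation}\label{gen}
\T(J)=2\int\frac{dX}{w_J},\qquad
a_i(J)=2\int\frac{J_i^2\sigma_i^2}{v_i\bar\tau_i}\,w_J\,dX,\qquad
\LL=\frac1{2\T}\sum_{i=1}^n\partial_i\,a_i\,\partial_i .
\end{equation}
Under $\mu$, the density of $J$ is proportional to the period $\T$. Our main result, Theorem \ref{main}, states that for every absolutely continuous initial distribution, \emph{$J(Mt)$ converges to the diffusion generated by $\LL$, and the energy becomes equipartitioned as $t\to\infty$}.

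A collision changes $J$ by $O(\ep)$, and the thermal stage contains about $\ep^{-2}$ collisions. We must therefore know the mean of $A$, given the past, up to $o(\ep)$. This is a question of linear response to the motion of the piston.

We approach it with an idea of Dragi\v cevi\'c and Hafouta \cite{DH}. They compare the fibre dynamics of a skew product over two different base maps by a telescopic sum. Its terms are distances between base orbits, damped by the exponential loss of memory in the fibres, so it is enough that base orbits separate slowly. Here the base consists of the piston, the speeds and the collision times. We compare three base motions: the true one, the \emph{driven} one ($\eta=0$), and the \emph{frozen} one ($\eta=V=0$). The theorems of \cite{DH} do not apply directly, because our fibres act back on the base and the fibre maps are discontinuous. Estimate \eqref{tele} is the form their argument takes in this setting.

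\subsection{Relation to earlier work}
\subsubsection{Pistons and billiards}
Neishtadt and Sinai \cite{NS} and Wright \cite{Wr} proved averaging up to times of order $M^{1/2}$. Wright only needs the frozen tables to be ergodic. A different limit, in which the number of particles grows with $M$, is treated for short times in \cite{CLS}. The closest result to ours is that of Chernov and Dolgopyat \cite{CD}. They follow a heavy disc and one light particle in a dispersing table up to times of order $M^{2/3}$, before friction becomes visible. We reach times of order $M$, where friction and noise balance, and we allow many particles.

Friction and thermalization by a chaotic system were derived formally in \cite{BR,Ja}, and studied numerically for billiards with a wall on a spring in \cite{STGR}. See \cite{BGNST} for a related model with rare interactions. Loss of memory for prescribed sequences of tables is proved in \cite{SYZ,DeL}.

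Our scatterers are smooth closed curves. A flat piston in a straight cylinder creates corners and is not covered.

\subsubsection{Smooth fast--slow systems}
Diffusion limits for fully coupled systems with smooth Anosov fast dynamics were obtained by Dolgopyat \cite{Do} and by Dolgopyat and Liverani \cite{DoL}. We borrow standard pairs from \cite{Do,CD} and the use of bounded variation from \cite{LY}. We write collisions in Shilnikov's cross form. Recovering the drift from reversibility is the usual fluctuation--dissipation argument (compare \cite{Ja,DoL}), and the final step is Kurtz's method of perturbed test functions \cite{EK}.

Two difficulties of the billiard case are avoided by using the invariance of $\mu$. We need no growth lemma for the system of $n$ particles, and no mixing of billiard flows.

\subsection{Structure of the paper}
Section \ref{SS} compares the true, driven and frozen motions. Section \ref{LR} shows that the drift of $J$ is given by a regular observable. In Section \ref{AV} we average this observable and identify the average. The main theorem is stated and proved in Section \ref{TS}, and Section \ref{EX} contains examples.

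\section{Statistical stability}\label{SS}
Fix a compact set $\K\subset\D$. We only consider pieces of trajectories on which $J$ is near $\K$. The speeds are then bounded above and below, and $|V|\le C\ep$. The constants $C,c>0$ and $\vartheta<1$ may change from line to line and do not depend on $\ep$, which is small. We put $L=\lceil\log^2\ep\rceil$, so that $\vartheta^L$ is smaller than every power of $\ep$. Vectors carry the maximum norm. Scatterers are lifted to the plane, and an \emph{event} is a collision of any particle.

Flights between different scatterers have lengths in a fixed interval $[\tau_0,\tau_1]$. Near a tangency, the distance from a particle to a scatterer is a strictly convex function of time between events. An event with impulse $\lambda$ of another particle changes its derivative by $O(\eta\lambda)$. So a particle can hit the same scatterer twice in a row only with an impulse at most $C\eta$ times the total impulse in between. Summing, we see that the total impulse in unit time is bounded. Hence
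\begin{equation}\label{slow}
y=(X,w,v_1,\dots,v_n)\ \text{ and }\ J\ \text{ change by }O(\ep)\text{ in unit time.}
\end{equation}
Moreover, repeated hits have $\lambda=O(\ep^2)$. The flux of $\mu$ through a hypersurface is proportional to the normal velocity, so they have probability $O(\ep^4)$ per unit time, and $O(\ep^2)$ up to time $CM$. This is negligible in all estimates below, and we discard these trajectories.

\subsection{Comparison along two base orbits}
Just after an event at time $t$, let $t^i$ be the time of the last collision of particle $i$. Let $X^i$ be the position of the piston at that time, $\e(\theta^i)$ the normal, and $v_i\e(\om^i)$ the outgoing velocity. Given a large number $N\le\ep^{-1/3}$, we write the state as $z=(\om,\theta,p)$, with base point
\[
p=\big(X,\ X^i,\ t/N,\ t^i/N,\ v_i,\ N^2V,\ N^4\eta\big)_{i\le n},\qquad 0\le\eta\le\ep^2 .
\]
Suppose that the next event is a collision of particle $i$. Put $\varphi=\om^i-\theta^i$ and $b=R\cos\varphi$. For $V=\eta=0$ and fixed $p$, elementary geometry gives
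\begin{equation}\label{geom}
d\om^i+d\om^{i+}=2\,d\theta^{i+},\qquad b^+d\theta^{i+}=-b\,d\theta^i-\tau\,d\om^i .
\end{equation}
The determinant $b^++2\tau$ is bounded below. By the implicit function theorem, the equations of the flight and the collision can be solved for $\om^i,\theta^{i+},\tau$ in a neighbourhood of fixed size (before rescaling) of any collision, even a tangential one. They become
\begin{equation}\label{cross}
\om^i=G(\theta^i,\om^{i+},p),\qquad\theta^{i+}=H(\theta^i,\om^{i+},p),\qquad p^+=\Pi p+P(\theta^i,\om^{i+},p).
\end{equation}
The other angles do not change. The linear map $\Pi$ copies $X$ to $X^i$ and $t^i$ to $t$, so $\|\Pi\|=1$. With $\kappa=1/N$, the derivatives of order one and two satisfy
\begin{equation}\label{bounds}
\partial G,\ \partial H=O(1),\qquad\partial P=O(1/N),\qquad\partial P=O(\kappa)\ \text{ if only angles are differentiated.}
\end{equation}
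Indeed, the times enter only through $t-t^i$, in terms which carry a factor $V$ or $\eta$. The increments of $X$ and $v_i$ carry such a factor, and the increment of $V$ carries a factor $\eta$.

For a single driven particle only $X$ and $\zeta=V/v$ matter, and their increments are $\zeta\tau$ and $O(\zeta^2)$. In this case we use the \emph{reduced base} $p=(X,N\zeta)$. Then \eqref{cross} and \eqref{bounds} hold with $\Pi=\mathrm{Id}$ and $\kappa=\ep$. For a frozen particle $P=0$, so we may take $\kappa=0$ and any $N$.

A solution of \eqref{cross} need not be a true orbit, since it may pass through a scatterer. We first work with solutions. A graph $\om\mapsto(\theta,p)$ is \emph{standard}, with constant $K$, if $D\theta$ is within $K\kappa$ of a diagonal matrix with entries in $[0,3/4]$, and
\[
\|D^2\theta\|\le K,\qquad\|Dp\|+\|D^2p\|\le K\kappa .
\]

\begin{lemma}\label{graph}
Let $z_0,z_1,\dots$ be a true orbit, and let $\W_0$ be a standard graph through $z_0$ over the ball of radius $r$ about $\om_0$. If $r$ and $1/N$ are small, then \eqref{cross} transforms $\W_0$ into graphs $\W_k$ over the balls of radius $r$ about $\om_k$. They are standard with a constant independent of $k$. The maps $g_k\colon\om_{k+1}\mapsto\om_k$ satisfy
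\[
\|Dg_k\|\le1,\qquad\|D^2g_k\|\le C,\qquad\|D(g_k\circ\dots\circ g_{k+j})\|\le C\vartheta^j .
\]
\end{lemma}

\begin{proof}
At a collision of particle $i$, the map $g$ changes only the $i$-th coordinate, which solves $g^i=G(\theta^i\circ g,\om^{i+},p\circ g)$. Let $\alpha=\partial_i\theta^i$ and $q=b^++2\tau+2b\alpha$. Substituting $d\theta^i=\alpha\,d\om^i+\upsilon$ in \eqref{geom} gives
\begin{equation}\label{lin}
d\om^i=-\frac{b^+d\om^{i+}+2b\upsilon}{q}+O(dp),\qquad
d\theta^{i+}=\frac{(\tau+b\alpha)\,d\om^{i+}-b\upsilon}{q}+O(dp),
\end{equation}
where the coefficients are correct up to $O(r+\ep)$. Up to this error, $|b^+|/q\le\vartheta$ and the new slope $(\tau+b\alpha)/q$ lies in $[c,1/2]$. Also, $\upsilon\mapsto-b\upsilon/q$ is a contraction for the norm $(b+\tau_0)|\upsilon|$, because $(b^++\tau_0)/q\le\vartheta$.

We argue by induction. While the graphs are standard, $\partial_jg^i=O(\kappa)$ for $j\ne i$, so the $i$-th row of $Dg$ has norm at most $\vartheta$. Thus $g$ is defined on the whole ball and maps it into the previous one. Every particle collides within a bounded number of events, so products of the $Dg_k$ contract exponentially.

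Next, $Dp^+=(\Pi+O(1/N))\,Dp\,Dg+O(\kappa)$, which bounds $Dp$. The off-diagonal part of $D\theta^i$ plays the role of $\upsilon$ in \eqref{lin}. It is contracted at collisions of particle $i$, up to $O(\|Dp\|)$. At other events it grows by $O(\kappa^2)$ at most, and the diagonal entry changes by $O(\kappa^2)$.

Differentiating twice gives \eqref{lin} again, with $d\om^{i+}=0$, $\upsilon=D^2\theta^i(Dg,Dg)$ and a bounded extra term. At other events $\|D^2\theta^i\|$ grows by $O(\kappa)$ at most. This bounds $D^2\theta$ and $D^2g$. Finally, $D^2p^+=(\Pi+O(1/N))D^2p(Dg,Dg)+O(\kappa)$. We choose the four constants in this order. Each enters the earlier estimates only multiplied by $\kappa\le1/N$, so the induction closes.
\end{proof}

\begin{lemma}\label{shadow}
In the setting of Lemma \ref{graph}, let $\tilde\W_0$ be a second standard graph over the same ball, with $\|\theta-\tilde\theta\|_{C^1}\le d$ and $\|p-\tilde p\|_{C^1}\le e$. Put $\delta_k=\vartheta^kd+\kappa d+e$. Assume that $m\le CN$, and that $d+Ne$ and $\delta_0/r$ are small. Then, for $k\le m$,
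\[
\|\W_k-\tilde\W_k\|_{C^1}+\|g_k-\tilde g_k\|_{C^1}\le C\delta_k .
\]
The solution $(\tilde z_k)$ which starts on $\tilde\W_0$ and has $\tilde\om_m=\om_m$ satisfies $|z_k-\tilde z_k|\le C\delta_k$.
\end{lemma}

\begin{proof}
Let $d_k$ and $e_k$ be the two distances after $k$ events. By \eqref{lin}, $\|g_k-\tilde g_k\|_{C^1}\le C(d_k+e_k)$. In particular, $\tilde g_k$ maps ball into ball while $d_k+e_k\ll r$. By \eqref{bounds},
\[
e_{k+1}\le(1+C/N)e_k+C\kappa d_k .
\]
Now use \eqref{lin} with $d\om^{i+}=0$ and $\upsilon=\tilde\theta^i-\theta^i$. The weighted $C^0$ distance between $\theta^i$ and $\tilde\theta^i$ is contracted at collisions of particle $i$, up to $Ce_k$. At other events it grows by at most $C\kappa\|g_k-\tilde g_k\|_{C^0}$. The distances between first derivatives obey the same inequalities, with the $C^0$ distances as an extra source. Therefore
\begin{equation}\label{tele}
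d_k\le C\vartheta^kd+C\sum_{j<k}\vartheta^{k-j}e_j .
\end{equation}
Since $\kappa\le1/N$ and $k\le CN$, Gronwall's inequality gives $e_k\le C(e+\kappa d)$, and then $d_k\le C\delta_k$. Finally, $|\om_k-\tilde\om_k|\le C\sum_{j\ge k}\vartheta^{j-k}\delta_j\le C\delta_k$.
\end{proof}

We call $(\tilde z_k)$ the \emph{shadow} of $(z_k)$. Two orbits which start on one graph and have the same shadow lie on the same graphs $\W_k$ and have the same $\om_m$. They therefore coincide.

\subsection{One particle}
In this subsection there is one driven or frozen particle. We use the reduced base, and $F$ denotes the collision map. A \emph{pair} $\nu$ is a signed measure $\rho(\om)\,d\om$ on a standard curve of outgoing states over an interval $I$. We extend $\rho$ by zero and put
\[
|\nu|=\int|\rho|,\qquad Z(\nu)=\var\rho .
\]
Along the curve $d\varphi/d\om\ge1/5$, so $|I|\le C$ and $|\nu|\le CZ(\nu)$. A \emph{family} is a sum or an integral of pairs, and $|\cdot|$ and $Z$ are summed or integrated. For instance, $\m_X$ is a family on the curves $\theta=\mathrm{const}$, with $Z\le C$.

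Let $B$ be a scatterer within reach, other than the one being left. Its \emph{clearance} is the least signed distance to $B$ along the outgoing ray, other scatterers being ignored. This is a Lipschitz function of $z$. Where it is small, its derivative along a standard curve is $\pm(l+b\theta')+O(\ep)$, where $l\ge\tau_0/2$ is the distance to the point of closest approach. Hence its zeros are at least $c$ apart, and a point where it equals a small number $s$ lies within $C|s|$ of a zero or of $\partial I$. In particular, $I$ splits into boundedly many \emph{continuity intervals}, on which the next collision is transversal, and $F\nu$ is a family.

\begin{lemma}\label{growth}
$Z(F^k\nu)\le\vartheta^kZ(\nu)+C|\nu|$.
\end{lemma}

\begin{proof}
It suffices to take $k=1$. Cut $I$ along a grid of small mesh $\delta$. For a suitable position of the grid, this increases $Z$ by at most $2|\nu|/\delta$. So assume that $|I|\le\delta$. Each clearance then has at most one zero in $I$.

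On the image $I'^+$ of a continuity interval $I'$, the new density is $\rho\circ g\,|g'|$. Since $\var(1_{I'}\rho)\le\var\rho$, its variation is at most $(\sup|g'|+C|I'^+|)\var\rho$. From $|g'|\ge c\cos\varphi^+-C\ep$ we get $|I'^+|\le C(\delta+\ep)^{1/2}$. If the clearance of the scatterer hit from $I'$ vanishes somewhere in $I$, then the collision is nearly tangential and $|g'|\le C(\delta+\ep)^{1/2}$.

At most one $I'$ is not of this kind. Indeed, its target is the first scatterer whose clearance is negative throughout $I$. The rays which reach this target are those on which the clearances of all earlier scatterers are positive, and they form an interval. On it $|g'|\le\vartheta$. Summing over $I'$ gives the factor $\vartheta+C(\delta+\ep)^{1/2}<1$.
\end{proof}

An \emph{orbit observable} of depth $m$ is a function $\Psi$ of the collisions $0,\dots,m$. It may depend on the scatterers hit, up to a common lattice translation, and it is bounded and Lipschitz in the coordinates $(\om,\theta,X)$ of these collisions. We write $\|\Psi\|$ for the sum of the two bounds. Both $A$ and $\tau$ are orbit observables of depth one.

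\begin{lemma}\label{stab}
Let $\nu,\tilde\nu$ be pairs with the same density, on curves at distances $d,e$ as in Lemma \ref{shadow}. Let $m\le CN$ and $Z=Z(\nu)$. For every $\Psi$ of depth $m$,
\[
|\nu(\Psi)-\tilde\nu(\Psi)|\le C(d+Ne)Z\|\Psi\| .
\]
Moreover, $F^m\nu-F^m\tilde\nu=\nu_1+\nu_2-\tilde\nu_2$, where the three families have variation at most $CZ$, $|\nu_1|\le C(d+Ne)Z$, and $\nu_2,\tilde\nu_2$ have the same densities on curves at $C^1$ distance at most $C\delta_m$.
\end{lemma}

\begin{proof}
We may assume that $\rho\ge0$ and that $d+Ne$ is small. Fix a large $\Lambda$. Let $\mathcal M\subset I$ be the set of points whose $k$-th image lies at distance at least $\Lambda\delta_k$ from the ends of its continuity interval, for every $k<m$. By Lemma \ref{growth}, the complement has mass at most $CZ\sum_k\delta_k\le C(d+Ne)Z$.

The shadow of a point of $\mathcal M$ is a true orbit. Indeed, at step $k$ the clearances of the target and of the scatterers before it are at least $c\Lambda\delta_k$ in absolute value. The next state is at distance at least $c\Lambda\delta_k$ from tangency. A displacement of size $C\delta_k$ preserves all these signs.

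Shadowing thus defines an injective map $\mathsf h\colon\mathcal M\to I$ with
\[
|\mathsf h-\mathrm{id}|\le C\delta_0,\qquad|\mathsf h'|=\prod_k|\tilde g_k'|/|g_k'|\ge1-C\sum_k\delta_k/|g_k'| .
\]
For any pair, $\int\rho/|g'|\,d\om=\int\rho\circ g\,d\om^+\le C\var\rho$. Also $\int_{\mathcal M}|\rho-\rho\circ\mathsf h|\le C\delta_0Z$. Hence $\int_{\mathcal M}(\rho-\rho\circ\mathsf h\,|\mathsf h'|)_+\le C(d+Ne)Z$. Comparing total masses, we find that $\mathsf h_*(1_{\mathcal M}\rho)$ is within $C(d+Ne)Z$ of $\rho$ in $L^1$. The first claim follows.

For the second, let $\nu_2=F^m(1_{\mathcal M}\nu)$, and let $\tilde\nu_2$ carry the same densities on the shadow curves. The image of $\mathcal M$ meets each curve of $F^m\nu$ in an interval, so $Z(\nu_2)\le CZ$. The remainder $\nu_1$ has the stated mass and variation.
\end{proof}

We shall apply the lemma to translations. Let $\chi_0$ be a smooth monotone function which is $0$ on $(-\infty,5]$ and $1$ on $[6,\infty)$. Let $\chi_1$ be a smooth probability density supported in $[0,1]^4$. For $\beta\gg\ep$ set
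\[
\mathcal S_\beta\Psi(z)=\chi_0\Big(\frac{\cos\varphi}\beta\Big)\int\Psi(\om+\beta r_1,\ \theta+\beta r_2,\ X+\ep\beta r_3,\ \zeta+\ep\beta r_4)\,\chi_1(r)\,dr .
\]
In the frozen case we put $\ep=0$ here. Then $\nu(\mathcal S_\beta\Psi)$ is an average of $\tilde\nu(\Psi)$ over translates $\tilde\nu$ of the cut-off pair. After changing $\nu$ and $\tilde\nu$ by pairs of mass $C\beta Z$ and variation $CZ$, they have the same density, and
\begin{equation}\label{transl}
d\le C\beta,\qquad e\le CN\ep\beta .
\end{equation}

We use one result on mixing. By Demers and Zhang \cite[Sections 2.4 and 2.6]{DZ}, including their remark on changes of arclength, the frozen maps satisfy
\begin{equation}\label{mix}
|\m_X(\psi_1\cdot\psi_2\circ F^k)-\m_X(\psi_1)\m_X(\psi_2)|\le C\vartheta^k\|\psi_1\|_{C^1}\|\psi_2\|_{C^1},
\end{equation}
uniformly for $X$ in a compact interval. Write $\Sigma_k\Psi=\sum_{j<k}\Psi\circ F^j$.

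\begin{lemma}\label{frozen}
Let $\nu$ be a frozen family in $Q(X)$, and let $\Psi$ have depth $m\ge1$ and $\|\Psi\|\le1$. With constants independent of $m$ and $X$:
\begin{enumerate}
\item $|\nu(\Psi\circ F^k)-\nu(1)\m_X(\Psi)|\le C\vartheta^kZ(\nu)$;
\item if $\m_X(\Psi)=0$, then $\big\|\max_{j\le k}|\Sigma_j\Psi|\big\|_{L^4(\m_X)}\le Cm\sqrt k$;
\item $|\m_X(\Psi)-\m_{X'}(\Psi)|\le Cm|X-X'|$, and $\sigma^2$ is continuous;
\item if $\nu$ is a probability measure, then $\nu((\Sigma_kA)^2)=k\sigma^2(X)+O(Z(\nu))$.
\end{enumerate}
\end{lemma}

\begin{proof}
In a fixed table $e=0$. So Lemma \ref{stab} gives $|\nu'(\Psi'-\mathcal S_\beta\Psi')|\le C\beta Z(\nu')\|\Psi'\|$ for all $\nu'$ and all depths. Use this to replace $\Psi$ by $\psi=\mathcal S_\beta\Psi$, and then $\psi\circ F^k$ by $\mathcal S_{\beta^2}(\psi\circ F^k)$. The error is $O(\beta Z)$. What remains is a correlation of two functions with $C^1$ norms $O(\beta^{-C}Z)$ and $O(\beta^{-1})$. Claim 1 follows from \eqref{mix}, with $\beta$ a small power of $\vartheta^k$.

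Along a curve of $F^m\nu$, the earlier collisions are uniformly Lipschitz functions of $\om_m$. Thus $Z(F^m(\Psi\nu))\le CZ(\nu)$. By claim 1,
\begin{equation}\label{cov}
|\nu(\Psi\cdot\Psi'\circ F^{m+k})-\nu(\Psi)\m_X(\Psi')|\le C\vartheta^kZ(\nu)\|\Psi'\| .
\end{equation}
Products of orbit observables are orbit observables. Splitting a product of four terms at its first or last gap gives $\m_X((\Sigma_k\Psi)^4)\le Cm^2k^2$. A fourth moment bound of this form, valid for all blocks, passes to the maximum \cite{Mo}. This is claim 2.

Claim 3 follows from Lemma \ref{stab} with $e=|X-X'|$, since the series for $\sigma^2$ converges uniformly by \eqref{cov}. Finally, claim 1 and \eqref{cov} show that $\nu(A\circ F^j\cdot A\circ F^{j+l})$ is within $CZ\vartheta^{\max(j,l)}$ of $\m_X(A\cdot A\circ F^l)$. Summing gives claim 4.
\end{proof}

\subsection{Many particles}
For $x\in\Omega$, let $\mathbf c$ list the next $m$ collisions of each particle. It records the scatterers, the angles $\om,\theta$, and the waiting times $\wt^i_0<\wt^i_1<\dots$. A \emph{window observable} of depth $m$ is a function
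\[
\Theta(x)=\mathcal G(y,X/\ep,\mathbf c),
\]
where $\mathcal G$ is bounded, is Lipschitz for each choice of the scatterers, and vanishes unless $J\in\K$. We write $\|\Theta\|$ for the sum of the two bounds. The argument $X/\ep$ allows rapid dependence on the position of the piston. Let $\Theta^{\rm fr}$ be the value obtained when $\mathbf c$ is computed in the frozen tables $Q_i(X)$. Let $\Theta^{\rm dr}$ be the value obtained when $\eta$ is set to $0$ after the last event. In both cases the particles do not interact.

Fix a coordinate box $\mathcal B\subset\Omega$. Let $\F_j$ be generated by $\mathcal B$ and by $J(0),J(1),\dots,J(j)$, rounded to $\ep^2\mathbb Z^n$. Let $\varsigma$ be the first $j$ at which the rounded value is outside $\K$. We call $(\xi,t)$ \emph{admissible} if, for some $j\le CM$, we have $t\in[j+L,j+L+1]$, $\xi$ is $\F_j$-measurable, and $|\xi|\le1_{\{\varsigma>j\}}$.

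\begin{maintheorem}\label{T1}
Let $\|\Theta\|\le1$ and let $(\xi,t)$ be admissible.
\begin{enumerate}
\item If the depth is at most $C\ep^{-1/20}$, then $|\mu(\Theta-\Theta^{\rm fr})|\le C\ep^{2/5}$.
\item If the depth is at most $CL$, then $|\mu(\xi\cdot(\Theta-\Theta^{\rm dr})(x_t))|\le C\ep^{6/5}$.
\item Fix $i$. Up to mass $C\ep^{6/5}$, $\xi\mu$ is a signed superposition, of total weight at most $1$, of probability measures with the following properties. The vector $y(t)$ is constant up to $O(\ep^3)$. The first driven collision of particle $i$ after time $t$ is distributed as a pair (for $N=L$) with $Z\le C\ep^{-3}$, along which $\wt^i_0$ is uniformly Lipschitz.
\end{enumerate}
\end{maintheorem}

\begin{remark}
The error in claim 2 is $o(\ep)$, so the recoil does not affect the linear response of the particles. Simultaneous collisions create discontinuities which need not be transversal to unstable directions. We only need to know that they are rarely approached, and this follows from the invariance of $\mu$.
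\end{remark}

\begin{proof}[Proof of Theorem \ref{T1}]
\emph{Regular trajectories.} Let $s\ge\ep^{7/2}$. A trajectory is \emph{$s$-regular} on a time interval if all impulses there are at least $\sqrt s$, the events are at least $s$ apart, and no particle comes within $s$ of a scatterer and leaves without hitting it. By the flux formula, each condition fails with probability $O(s)$ per unit time. For the second, another particle must be within $O(s)$ of a wall at a collision. For the third, the particle must cross the curve at distance $s$ from the scatterer with normal velocity $O(\sqrt s)$.

A solution of \eqref{cross} whose unscaled coordinates stay within $cs^{3/2}$ of an $s$-regular orbit is a true orbit. Indeed, its events come in the same order, and near misses remain misses. During an approach or a departure, the distance to the scatterer changes monotonically at rate at least $c\sqrt s$ on both trajectories, so there is no extra contact. Also, the forward map has derivative $O(1/\lambda)$. Hence $|\det Dg_k|\ge c\sqrt s$ on an $s$-regular orbit.

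\emph{Initial graphs.} At time $0$, prolong each particle's ray backwards to $\partial Q_i(X)$, and treat the point found as its last collision, with $X^i=X$. In these coordinates $\mu$ disintegrates over the graphs on which $\theta$ and $p$ are constant, with density proportional to $\prod_i\cos\varphi^i$. We require the prolonged rays to be $s$-regular, with $\cos\varphi^i\ge\sqrt s+C\ep$, and we forbid events before time $s$. This costs $O(s+\ep^2)$.

On the images of such a graph, all unscaled coordinates have bounded first and second derivatives, by Lemma \ref{graph}. Hence $DV^+=DV\,Dg+O(\ep^2)$ and $DX^+=DX\,Dg+O(\ep)$, and likewise for second derivatives. It follows that
\begin{equation}\label{fine}
V/\ep^2,\ X/\ep\ \text{ and }\ X^i/\ep\ \text{ have bounded first and second derivatives.}
\end{equation}

\emph{Claim 1.} Take $N=\ep^{-1/20}$ and $s=\ep^{1/2}$. Compare the initial graph with its copy with $V=\eta=0$, so that $d=0$ and $e\le CN^2\ep$. Outside a set of measure $CNs$, the orbit is $s$-regular up to time $CN$. Its shadow is then a true frozen orbit, because $Ne\ll s^{3/2}$. Shadowing is injective, preserves $y$, and changes $\mathbf c$ by $O(Ne)$. Its Jacobian with respect to $\mu$ is $1+O(Ne/\sqrt s)$. All these errors are $O(\ep^{2/5})$.

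\emph{Claim 2.} Take $N=L$ and $s=\ep^{5/4}$. Call a point of $\{\varsigma>j\}$ good if the following hold:
\begin{itemize}
\item its orbit is $\ep^{13/4}$-regular on $[0,t]$ and $s$-regular on $[t-L,t+CL]$;
\item there is no event within $s$ of time $t$;
\item it is not within $\ep^{10}$ of $\partial\mathcal B$, and at the times $0,\dots,j$ it is not within $\ep^{10}$ of an event or of a discontinuity of the rounding.
\end{itemize}
By invariance, the other points have measure $O(L\ep^{5/4})$.

Let $x$ be good, with $k$ events before time $t$. Apply Lemma \ref{shadow} to $\W_k$ and its copy with $\eta=0$, for a fixed number $m=CL$ of further events. Here $d=0$ and $e=L^4\ep^2$. Pull the shadow back by $g_0\circ\dots\circ g_{k-1}$ to a point $\mathsf h(x)$ of the initial graph. At an event $l<k$ the two trajectories are $C\vartheta^{k-l}e$ apart, which is $O(\vartheta^L)$ before time $t-L$. Since $Le\ll s^{3/2}$, the new trajectory is a true orbit up to event $k$ and a true driven orbit afterwards. It lies in the same atom of $\F_j$.

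By \eqref{fine}, $\Theta(x_t)$ differs from $\Theta^{\rm dr}(\mathsf h(x)_t)$ by $O(Le)$. The map $\mathsf h$ is injective. Its Jacobian is the product of the ratios of the determinants $\det Dg_l$ along the two trajectories, times the ratio of the initial densities. It is therefore $1+O(Le/\sqrt s)$. So $\mathsf h$ maps the good set onto all but $O(\ep^{6/5})$ of $\{\varsigma>j\}$, and claim 2 follows by a change of variables.

\emph{Claim 3.} For good $x$, take the cube of a grid of mesh about $\ep^3$ which contains $\om_k$, and pull it back to the initial graph. As above, we obtain true orbits, in one atom of $\F_j$, with $k$ events before time $t$. Two such sets are disjoint or equal, since they are images of a cube under inverse branches of a local diffeomorphism. On each, the conditional density of $\om_k$ is constant up to a factor $1+O(\ep^2)$. Replace it by a constant and slice the cube parallel to the $\om^i$ axis.

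The driven piston stays within $O(\ep^2)$ of the true one for a bounded time. By $s$-regularity, all points of a slice therefore hit the same scatterer transversally. One more step of Lemma \ref{graph}, together with \eqref{fine}, shows that the image is a standard curve for the reduced base, with the stated properties.
\end{proof}

\section{Linear response}\label{LR}
We do not compute the response of the particles to the motion of the piston. It is enough to show that, up to $o(\ep)$, it is given by a function which is regular on the scale $L^{-C}$.

\subsection{Response of one driven particle}
\begin{maintheorem}\label{T2}
Take $N=L$. There is a function $\phi$ of $(\om,\theta,X/\ep,\zeta/\ep)$, with supremum and Lipschitz constant at most $L^C$, such that for every family $\nu$,
\[
|\nu(A\circ F^{3L})-\ep\,\nu(\phi)|\le C\ep L^{-1}Z(\nu).
\]
\end{maintheorem}

\begin{proof}
We first claim that
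\begin{equation}\label{first}
|\nu(A\circ F^{2L})|\le C\ep L^2\big(|\nu|+\vartheta^LZ(\nu)\big).
\end{equation}
Take a pair $\nu'$ of $F^L\nu$, and remove the part where $\cos\varphi\le C\ep$, which has mass $O(\ep Z(\nu'))$. Compare the rest with the frozen pair which has the same $\theta$ and $\rho$ and a constant $X$ taken from the curve. Here $d=0$ and $e\le CL\ep$. By Lemmas \ref{stab} and \ref{frozen}, and since $\m_X(A)=0$, we get $|\nu'(A\circ F^L)|\le C\ep L^2Z(\nu')$. Now \eqref{first} follows from Lemma \ref{growth}.

Let $\beta=L^{-3}$ and $\phi=\ep^{-1}\mathcal S_\beta(A\circ F^{3L})$. The values of $\ep\phi$ and of its first derivatives are integrals of $A\circ F^{3L}$ against families whose mass and variation are $O(\beta^{-2})$. So \eqref{first} and Lemma \ref{growth} give the bounds on $\phi$.

It remains to compare a pair $\nu$ with a translate $\tilde\nu$. By \eqref{first}, a family of mass $C\beta Z$ and variation $CZ$ contributes $O(\ep L^2\beta Z)$. We may therefore assume that the densities agree and that \eqref{transl} holds. Apply Lemma \ref{stab} with $m=L$. The family $\nu_1$ has mass $O(\beta Z)$, so it also contributes $O(\ep L^2\beta Z)$. The curves of $\nu_2$ and $\tilde\nu_2$ are at distance $C\delta_L\le CL\ep\beta$. A second application of Lemma \ref{stab} gives
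\[
|(\nu_2-\tilde\nu_2)(A\circ F^{2L})|\le C\ep L^2\beta Z .\qedhere
\]
\end{proof}

\subsection{Response of the coupled system}
\begin{maintheorem}\label{T3}
Let $f$ be a smooth function supported in the interior of $\K$. There are functions $\Gamma=O(\ep)$ and $\mathcal C=O(\ep L)$ on $\Omega$, and a window observable $\Theta_f$ of depth $CL$ and norm $L^C$, such that
\begin{equation}\label{cob}
\frac d{dt}\big(f(J)+\mathcal C\big)(x_t)=\Gamma(x_t)
\end{equation}
and, uniformly over admissible $(\xi,t)$,
\begin{equation}\label{resp}
\mu\big(\xi\cdot(\Gamma-\ep^2\Theta_f)(x_t)\big)=o(\ep^2).
\end{equation}
\end{maintheorem}

\begin{proof}
Let $\hat J_i$ be the value of $J_i$ just after the last collision of particle $i$. Let $\Delta^i_l$ be the jump of $f(\hat J)$ at time $\wt^i_l$. Fix a smooth probability density $\chi$ supported in $(0,t_*)$, where $t_*$ is shorter than every flight. Put
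\[
\Gamma=\sum_i\chi(\wt_0^i)\Delta^i_{4L+1},\qquad
\mathcal C=f(\hat J)-f(J)+\sum_i\Big(\sum_{l\le4L}\Delta^i_l+\Delta^i_{4L+1}\int_{\wt^i_0}^\infty\chi\Big).
\]
Then $f(J)+\mathcal C$ is continuous across events, and \eqref{cob} holds.

By \eqref{rule}, a collision changes $v_i^2$ by $4\lambda uV-4\eta\lambda^2u^2$. So the jump of $\hat J_i$ is $J_iVA/v_i+O(\ep^2)$. The increment of $y$ at an event, or between two events, is $\ep$ times a smooth function of $\ep$, $y$ and the collision data. Taylor expansion about the present value of $y$ gives
\begin{equation}\label{taylor}
\Gamma=\ep\sum_i\psi_i(y)\chi(\wt^i_0)A^i_{4L}+\ep^2\Xi+O(\ep^3L^C),\qquad\psi_i=\partial_if(J)\,J_iw/v_i .
\end{equation}
Here $A^i_{4L}$ is the value of $A$ on the flight of particle $i$ which starts at time $\wt^i_{4L}$, computed with the piston at $X+V\wt$ at time $\wt$. The function $\Xi$ is a sum of at most $L^C$ terms. Each is a window observable of norm $L^C$, multiplied by indicators that one collision precedes another.

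Smooth these indicators on the scale $L^{-C'}$, with $C'$ large. Two events of the window are that close with probability $O(L^{1-C'})$. Thus we change $\Xi$ by $o(1)$ in $L^1(\mu)$, and we obtain a window observable $\Xi'$.

In the first sum of \eqref{taylor}, pass to the driven motion by Theorem \ref{T1}(2), and decompose $\xi\mu$ by Theorem \ref{T1}(3). The factor $\psi_i$ is constant up to $O(\ep^3)$, and $\chi(\wt^i_0)$ can be absorbed in the density. We obtain pairs $\nu$ with $|\nu|\le C$ and $Z(\nu)\le C\ep^{-3}$. By Lemma \ref{growth}, $Z(F^L\nu)\le C$. Theorem \ref{T2} for the $i$-th table then gives
\[
\nu(A\circ F^{4L})=\ep\,\nu(\phi_i\circ F^L)+O(\ep/L).
\]
Returning to the true motion by Theorem \ref{T1}(2), we obtain \eqref{resp} with
\[
\Theta_f=\Xi'+\sum_i\psi_i(y)\chi(\wt_0^i)\,\phi_i\big(\om^i_L,\ \theta^i_L,\ X/\ep+w\wt^i_L,\ w/v_i\big).\qedhere
\]
\end{proof}

\section{Averaging and the asymptotic variance}\label{AV}
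In this section $N=\ep^{-1/20}$, $\delta=\ep^{1/4000}$ and $T=1/(\ep\delta)$.

\subsection{Time averages of window observables}
For $\Theta=\mathcal G(y,X/\ep,\mathbf c)$, let $\hat\Theta(y,s)$ be the mean of $\mathcal G(y,s,\mathbf c)$ over the positions and directions of the particles in the frozen tables. Define
\[
\bar\Theta(J)=\frac1{\T(J)}\sum_\pm\int\hat\Theta\big((X,\pm w_J,v_1,\dots,v_n),X/\ep\big)\frac{dX}{w_J},\qquad v_i=\sqrt{2J_i/S_i(X)} .
\]

\begin{maintheorem}\label{T4}
If $\Theta$ has depth at most $CL$ and norm at most $L^C$, then
\[
\Big\|\frac1T\int_0^T\Theta(x_t)\,dt-\bar\Theta(J)\Big\|_{L^1(\mu)}\le L^C\delta,\qquad
|\bar\Theta(J)-\bar\Theta(J')|\le L^C|J-J'|^{1/4}.
\]
\end{maintheorem}

\begin{remark}
One has to exclude resonances between different particles, and between a particle and the phase $X/\ep$. The speeds have a density under $\mu$, so this can be done by averaging over them.
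\end{remark}

\begin{proof}[Proof of Theorem \ref{T4}]
Fix all arguments except the position and direction of one frozen particle. The integral of $\mathcal G$ over a flight of this particle is an orbit observable of norm $L^C$. Applying Lemma \ref{frozen}(3) to one particle at a time, we see that $\hat\Theta$ has Lipschitz constant $L^C$. Let $\Phi^r$ be the frozen flow with unit speed. If $\psi$ is such a function of one particle, with its mean subtracted, then Lemma \ref{frozen}(2) gives
\begin{equation}\label{erg}
\Big\|\frac1l\int_0^l\psi\circ\Phi^r\,dr\Big\|_{L^2}\le L^Cl^{-1/2}.
\end{equation}

\emph{Step 1: the particles.} We claim that
\begin{equation}\label{step}
\Big\|\frac1N\int_0^N\big(\Theta(x_t)-\hat\Theta(y(t),X(t)/\ep)\big)dt\Big\|_{L^1(\mu)}\le L^CN^{-1/16}\le\delta^{10}.
\end{equation}
By \eqref{slow}, we may replace $y(t)$ by $y(0)$ and $X(t)/\ep$ by $X(0)/\ep+w(0)t$, at a cost of $\ep N^2L^C$. The absolute value of the average is then a window observable of depth $CN$ and norm $L^C$. By Theorem \ref{T1}(1), we may assume that the tables are frozen.

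Multiplying $(w,v_1,\dots,v_n)$ by a factor in $[1,1+N^{-1/16}]$ only reparametrizes the frozen motion. It changes the average by $L^CN^{-1/16}$ at most. If the factor is chosen uniformly at random, then $y$ has a density bounded by $CN^{1/16}$. So it suffices to prove the bound $L^CN^{-1/8}$ when $y$ is distributed by Lebesgue measure on a box.

Let $E_i$ denote the mean over the position and direction of particle $i$, and write
\[
\mathcal G-\hat\Theta=\sum_iE_1\cdots E_{i-1}(1-E_i)\mathcal G .
\]
In the $i$-th term fix $X$, $w$ and the initial data of the other particles. Restrict $v_i$ to an interval $I$ of length $N^{-1/2}$. At a cost of $L^CN^{-1/2}$, the term has the form $\psi_t\circ\Phi^{v_it}$, where $\psi_t$ has mean zero and does not depend on $v_i\in I$. By \eqref{erg},
\begin{align*}
\frac1{|I|}\int_I\Big\|\frac1N\int_0^N\psi_t\circ\Phi^{vt}dt\Big\|_{L^2}^2dv
&=\frac1{N^2}\iint\Big\langle\frac1{|I|}\int_I\psi_t\circ\Phi^{v(t-t')}dv,\ \psi_{t'}\Big\rangle dt\,dt'\\
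&\le\frac{L^C}{N^2}\iint\big(|I|\,|t-t'|\big)^{-1/2}dt\,dt'\le L^CN^{-1/4}.
\end{align*}
This proves \eqref{step}.

\emph{Step 2: $J$ is almost constant.} The first sum in \eqref{taylor} is a window observable whose frozen mean is $O(\ep L)$, because $\m_X(A)=0$. Split $[0,T]$ into intervals of length $N$. By \eqref{cob}, \eqref{step} and invariance,
\[
\mu\Big(\sup_{t\le T}|f(J(t))-f(J(0))|\Big)\le C\ep T\delta^{10}=C\delta^9 .
\]
Apply this, with a larger compact set, to a cutoff function which equals $1$ near $\K$ and to cut-off coordinate functions. Outside a set of measure $C\delta^5$, either $J$ avoids $\K$ on $[0,T]$, in which case both terms in the theorem vanish, or $|J(t)-J(0)|\le\delta^4$ on $[0,T]$.

\emph{Step 3: the piston.} In the second case put $J=J(0)$. By conservation of energy, $w(t)^2=2(1-U_J(X(t)))+O(\delta^4)$. So the piston crosses the interval $\{w_J\ge\delta\}$ monotonically, in alternating directions. On a crossing we substitute $dt=dX/(\ep|w|)$. Two successive crossings last $\ep^{-1}(\T(J)+O(\delta))$, and the integral of $\hat\Theta$ over them is
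\[
\ep^{-1}\big(\T(J)\bar\Theta(J)+O(L^C\delta)\big).
\]
At all other times $|w|\le2\delta$. By invariance, these times form a fraction $O(\delta)$ of $[0,T]$ on average. Incomplete crossings at the ends also form a fraction $O(\delta)$. Together with \eqref{step}, this proves the first estimate. The second follows in the same way, by cutting the integral for $\bar\Theta$ at $w_J=|J-J'|^{1/4}$.
\end{proof}

\subsection{Identification of the drift}
Since $\sigma_i^2$ is continuous and the turning points are simple, differentiation under the integral shows that $a_i\in C^1(\D)$. Thus $\LL f$ is continuous.

\begin{lemma}\label{ident}
$\|\bar\Theta_f(J)-\LL f(J)\|_{L^1(\mu)}\to0$ as $\ep\to0$.
\end{lemma}

\begin{proof}
Let $g$ be supported in a small fixed neighbourhood of the support of $f$, with $|g|\le1$ and $\|g\|_{C^2}\le L^C$. Write $\Delta g=g(J(N))-g(J(0))$, and similarly for $f$. Reversing all velocities preserves $\mu$ and $J$, so the pair $(J(0),J(N))$ is exchangeable. Therefore
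\begin{equation}\label{rev}
\mu\big(g(J(0))\,\Delta f\big)=-\tfrac12\,\mu(\Delta g\,\Delta f).
\end{equation}

We start with the right side. Let $\Sigma^i$ be the sum of $A$ over the flights of particle $i$ in $[0,N]$, with a smooth cutoff of unit width at time $N$. As in \eqref{taylor}, $\Delta f=\ep\sum_i\psi_i\Sigma^i+O(\ep)$. The same holds for $g$ with error $O(\ep L^C)$. By Theorem \ref{T1}(1), we may compute second moments of the $\Sigma^i$ in the frozen tables, with error $O(L^CN^2\ep^{2/5})$.

There the particles are independent given $y$. Let $k=\lfloor Nv_i/\bar\tau_i\rfloor$. By Lemma \ref{frozen}(2) for $\tau-\bar\tau_i$, the number of flights is within $N^{3/4}$ of $k$, except with probability $O(1/N)$. The same lemma for $A$ gives $\|\Sigma^i-\Sigma_kA\|_{L^2}\le CN^{3/8}$. The law of the first collision is a family with $Z\le C$. By Lemma \ref{frozen}(1) and (4), the mean of $\Sigma^i\Sigma^j$ is therefore $1_{\{i=j\}}Nv_i\sigma_i^2/\bar\tau_i+O(N^{7/8})$. Thus $\|\Delta g\|_{L^2}\le\ep L^C\sqrt N$, and the right side of \eqref{rev} equals
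\[
-\frac{\ep^2N}2\Big(\sum_i\mu\Big(\partial_if\,\partial_ig\,\frac{J_i^2w^2\sigma_i^2}{v_i\bar\tau_i}\Big)+o(1)\Big)=\ep^2N\big(\mu(g\,\LL f)+o(1)\big).
\]
The last equality is an integration by parts, using \eqref{gen}.

On the left side we use \eqref{cob}. By invariance, the terms with $\mathcal C$ contribute at most $C\ep L\|\Delta g\|_{L^1}=o(\ep^2N)$. For $L\le t\le N$, apply \eqref{resp} with $\xi$ equal to $g$ at the rounded value of $J(0)$. With \eqref{slow} and invariance, this gives
\[
\mu\big(g(J(0))\Gamma(x_t)\big)=\ep^2\big(\mu(g\Theta_f)+o(1)\big).
\]
For $t<L$, replacing $J(0)$ by $J(t-L)$ shows that this integral is $O(\ep^2L^C)$. Finally, Theorem \ref{T4} for $g\Theta_f$ gives $\mu(g\Theta_f)=\mu(g\bar\Theta_f)+o(1)$.

We conclude that $\mu(g\cdot(\bar\Theta_f-\LL f))\to0$. By Theorem \ref{T4}, the oscillation of $\bar\Theta_f-\LL f$ on balls of radius $L^{-C'}$ tends to zero if $C'$ is large. It remains to take for $g$ the sign of this function, mollified on that scale.
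\end{proof}

\section{The thermal stage}\label{TS}
\begin{maintheorem}\label{main}
Assume (H1)--(H3). Let the initial condition have a distribution $\mathbb P$ which is absolutely continuous with respect to $\mu$ and does not depend on $M$. Then:
\begin{enumerate}
\item as $M\to\infty$, the process $(J(Mt))_{t\ge0}$ converges in distribution, uniformly on compact time intervals, to the diffusion $Y$ with generator \eqref{gen} and initial law $J_*\mathbb P$;
\item $Y$ never reaches $\partial\D$, and as $t\to\infty$ its law converges in total variation to $\T\,dJ/\int\T\,dJ$;
\item for every continuous function $\psi$ of $y=(X,w,v_1,\dots,v_n)$,
\[
\lim_{t\to\infty}\ \lim_{M\to\infty}\ \mathbb E\int_t^{t+1}\psi(y(Mr))\,dr=\mu(\psi).
\]
In particular, in this limit every particle has the same mean kinetic energy, equal to twice that of the piston.
\end{enumerate}
\end{maintheorem}

\begin{proof}
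\emph{The limit process.} By (H3), $a_i>0$ on $\D$. So $\LL$ is elliptic with continuous coefficients, and its martingale problem has a unique solution up to the exit from any compact set \cite{SV}. One solution is the diffusion $Y$ of the closure of the form
\[
\mathcal Q(g)=\tfrac12\sum_i\int a_i(\partial_ig)^2\,dJ,\qquad g\in C_c^\infty(\D)\subset L^2(\T\,dJ).
\]

Let $\mathcal E(J)=1-\min U_J$. This function is Lipschitz, with $\partial_i\mathcal E\le-c$. When $\mathcal E$ is small, $J$ is bounded away from the origin, so $U_J''\ge c$ by (H2). Hence $a_i\le CJ_i^{3/2}\mathcal E$. Let $\chi_r$ be $0$ below $r^2$, $1$ above $r$, and linear in the logarithm in between. The functions $g_r=\chi_r(\mathcal E)\prod_i\chi_r(J_i)$ have compact support and tend to $1$ as $r\to0$, and $\mathcal Q(g_r)\le C/|\log r|$. A form which admits such functions is recurrent, hence conservative \cite[Section 1.6]{FOT}. Thus $Y$ stays in $\D$.

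The set $\D$ is connected, so $\mathcal Q$ vanishes only on constants. By the spectral theorem, the semigroup converges strongly in $L^2$ to the projection on the constants. This proves claim 2.

\emph{Convergence.} Approximating in total variation, we may assume that $\mathbb P=\mu(\cdot\,|\,\mathcal B)$ for a box $\mathcal B$. Take $\K$ large and $f$ as in Theorem \ref{T3}. Put
\[
f^\ep(x)=f(J)+\mathcal C(x)+\ep^2\int_0^T(1-r/T)\,\Theta_f(x_r)\,dr .
\]
Then $f^\ep=f(J)+o(1)$ uniformly, because $\ep^2TL^C\to0$. Moreover,
\[
\frac d{dt}f^\ep(x_t)=(\Gamma-\ep^2\Theta_f)(x_t)+\frac{\ep^2}T\int_0^T\Theta_f(x_{t+r})\,dr .
\]
Let $f_j=\mathbb E(f^\ep(x_{j+L})\,|\,\F_j)$. By \eqref{slow}, $f_j=f(J(j))+o(1)$ uniformly. Take the supremum over $\xi$ in \eqref{resp}, and use Theorem \ref{T4}, Lemma \ref{ident} and the invariance of $\mu$. Uniformly in $j\le CM$, we obtain
\[
\mathbb E\Big(1_{\{\varsigma>j\}}\big|\mathbb E(f_{j+1}-f_j\,|\,\F_j)-\ep^2\LL f(J(j))\big|\Big)=o(\ep^2).
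\]
Summing over $j$, we find that
\[
f(J(Mt))-\int_0^t\LL f(J(Mr))\,dr,
\]
stopped at $\varsigma/M$, is a martingale plus a process whose supremum over a bounded interval tends to zero in $L^1$. The jumps of $J$ are $O(\ep)$. Take $f$ equal to $J_i$ or $J_iJ_j$ on a compact subset of the interior of $\K$. This identifies the drift and the quadratic variation, and the diffusion approximation theorem \cite[Theorem 7.4.1]{EK} gives convergence to $Y$ up to the exit from that subset. Since $\K$ is arbitrary and $Y$ stays in $\D$, claim 1 follows.

\emph{Equilibrium.} We may still assume that $\mathbb P\le C\mu$. By invariance, it is then enough to treat Lipschitz functions $\psi$ which vanish unless $J\in\K$. Theorem \ref{T4} lets us replace $\psi(y)$ by $\bar\psi(J)$, which is its conditional expectation given $J$. Claim 3 now follows from claims 1 and 2. Under $\mu$ and given $X$, the vector formed by $w$ and the $n$ velocities is uniform on a sphere in $\mathbb R^{2n+1}$. This gives the last assertion.
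\end{proof}

\section{Examples of tables and pistons}\label{EX}
\subsection{The condition (H3)}
The following is a Liv\v sic-type criterion.

\begin{lemma}\label{livsic}
Let $\ell(X)$ be the length of a periodic orbit without tangential collisions in $Q_i(X)$, continued in $X$. If $(\ell^2/S_i)'(X)\ne0$, then $\sigma_i^2(X)>0$.
\end{lemma}

\begin{proof}
The first variation formula gives $\ell'=-2\sum u\cos\varphi$. So the sum of $A$ over the orbit is $\alpha=-\ell\,(\log(\ell^2/S_i))'\ne0$. Suppose that $\sigma_i^2(X)=0$. By Lemma \ref{frozen}(4), the sums $\Sigma_kA$ are bounded in $L^2(\m_X)$. Hence $A=\psi\circ F-\psi$ for some $\psi\in L^2(\m_X)$.

Let $m$ be the period. Take a small parallelogram about a point of the orbit, with sides along the eigendirections of $DF^m$. Let $\nu_k$ be $\m_X$ conditioned on staying in it for $k$ iterates of $F^m$. By bounded distortion near the periodic orbit, $F^{km}\nu_k$ is a family with $Z\le C$. The same holds for the time reversal of $\nu_k$. By Lemma \ref{frozen}(4), the sums of $A$ over $j$ flights before time $0$ and after time $km$ are bounded in $L^2(\nu_k)$, uniformly in $j$ and $k$. The sum in between is $k\alpha+O(1)$. Thus
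\[
\|\psi\circ F^{km+j}-\psi\circ F^{-j}\|_{L^2(\nu_k)}\ge k|\alpha|-C .
\]
By mixing, the upper limit of the left side as $j\to\infty$ is at most $2\|\psi\|_{L^2(\m_X)}$. This is impossible for large $k$.
\end{proof}

\subsection{The pistons}
\paragraph{Two gases competing for area.}
Take two copies of the torus of the triangular lattice with unit spacing. Remove discs of radii $r_\pm(X)=(r_0^2\pm X)^{1/2}$, where $\sqrt3/4<r_0<1/2$. One chamber gains exactly the area that the other loses. Put any numbers of particles in the two chambers.

Let $U$ be any smooth convex potential, with minimum below $1$, such that both radii stay in $(\sqrt3/4,1/2)$ on $\{U\le1\}$. It may vanish except near the ends of this interval. Then (H1) holds, and (H2) holds because $1/S_\pm$ are strictly convex. For the orbit between neighbouring discs,
\[
\frac{\ell^2}S=\frac{4(1-2r)^2}{\sqrt3/2-\pi r^2},
\]
whose logarithmic derivative vanishes only at $r=\sqrt3/\pi>1/2$. So (H3) holds. By Theorem \ref{main}, the two gases reach the same temperature on the time scale $M$, whatever their initial temperatures.

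\paragraph{A rigid disc on a spring.}
In a table with finite horizon, let one circular scatterer slide along a line. Attach it to a spring which is stiff enough for (H1) to hold, and add $n$ particles. The area is constant and $U''>0$, so (H2) holds. Suppose that the shortest segment from the disc to some fixed scatterer is unobstructed and is not perpendicular to the line. Then Lemma \ref{livsic} gives (H3). Here $J_i$ is a constant multiple of the energy of particle $i$, and Theorem \ref{main} describes the damping and thermalization of the oscillator. Two such discs, joined by a rod and placed in different tables, conduct heat from one table to the other.

\end{document}
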